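\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\eps}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\Taut}{\mathrm{Taut}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}

\title[Lebesgue spectrum for translation surfaces and billiards]
{Lebesgue spectrum for stretched translation surfaces and rectilinear billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be any compact translation surface, and let $M^\lam$ be obtained by
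stretching $M$ horizontally by a factor $\lam>0$. We prove that, for all $\lam$
outside a set of Hausdorff dimension less than one, the geodesic flow of $M^\lam$
has countable Lebesgue spectrum on the orthogonal complement of the functions of
the direction. The same holds for the billiard flow in the stretched copies of any
polygon with horizontal and vertical sides. The proof assembles the spectral
measures of the directional flows into one planar measure, shows that off
countably many lines it has dimension greater than one, and projects it.
\end{abstract}

\maketitle

\section{Translation flows: ergodicity, mixing and spectrum}

Throughout, $e(t)=e^{2\pi it}$, $|A|$ is the Lebesgue measure of $A\subset\R$,
and $\#A$ is the cardinality of $A$.

A translation surface is a pair $M=(X,\omega)$, where $X$ is a compact connected
Riemann surface and $\omega\ne0$ is a holomorphic $1$-form. Away from the finite
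set $\Sigma$ of its zeros (the cone points) there are local coordinates in which
$\omega=dx+i\,dy$. Each direction defines an area preserving unit speed flow on
$X$, whose first return maps to transversal segments are IETs (interval exchange
transformations). Together these flows form the \emph{geodesic flow} on
$X\times S^1$. The billiard flow in a rational polygon unfolds to the
restriction of such a geodesic flow to an arc of directions.

Katok \cite{Ka} proved that no directional flow is mixing. Kerckhoff, Masur and
Smillie \cite{KMS} proved that on every surface almost all of them are uniquely
ergodic.

Avila and Forni \cite{AF} proved weak mixing for typical surfaces of genus at
least two, and Avila and Delecroix \cite{AD} proved it in almost every direction
on non-arithmetic Veech surfaces. Arana-Herrera, Chaika and Forni \cite{ACF}
showed that a surface is weakly mixing in almost every direction exactly when it
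has no affine map onto a circle. For typical surfaces, H\"older bounds on the
spectral measures are due to Forni \cite{Fo22} and to Bufetov and Solomyak
\cite{BS}.

Boshernitzan \cite{Bo} obtained weak mixing from a single auxiliary parameter.
He started from an arbitrary ergodic IET and showed that the map induced on
$[0,t)$ is weakly mixing for almost every $t$. Our theorem has the same form. We
start from an arbitrary surface and vary one parameter, which changes the timing
of the orbits but not the orbits themselves.

Katok's theorem does not apply to the geodesic flow as a whole. On a flat torus
this flow has countable Lebesgue spectrum, apart from its invariant functions,
because the eigenvalues move with the direction. In higher genus there are
usually no eigenvalues to move, and much less is known. Chaika and Forni
\cite{CF} proved that almost every two directional flows have no common non-zero
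eigenvalue, so the geodesic flow has none. Chaika and Hubert \cite{CH}, motivated
by a question of Boshernitzan, proved that on almost every affine image of any
surface large circles equidistribute along a set of radii of density one. These
results concern the continuity of the spectrum. We know of no earlier
determination of the spectral type of the geodesic flow on a surface of genus at
least two, or of the billiard flow in a non-integrable polygon.

For irrational polygons the strongest result we know is the weak mixing of
triangles \cite{OA}. The existence of a mixing polygon is listed as open in
\cite{Fo23}.

\section{The results.}

Fix a translation surface $M$, normalized to have area one. For $\lam>0$ let
$M^\lam$ be the surface with coordinates $(\lam x,y)$. For an arc of directions
$\Theta$ (possibly the whole circle), let $\cH(M^\lam,\Theta)$ be the space of
functions in $L^2(X\times\Theta)$ that have mean zero on almost every fibre
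$X\times\{\vartheta\}$. By \cite{KMS}, this is the orthogonal complement of the
invariant functions. A unitary group has \emph{countable Lebesgue spectrum} if it
is equivalent to the sum of countably infinitely many copies of the translation
group on $L^2(\R)$.

\begin{thm}\label{thm:main}
For every translation surface $M$ there is a set $E\subset(0,\infty)$ of
Hausdorff dimension less than one with the following property. If $\lam\notin E$,
then for every arc $\Theta$ the geodesic flow of $M^\lam$ has countable Lebesgue
spectrum on $\cH(M^\lam,\Theta)$.
\end{thm}

A polygon is \emph{rectilinear} if all its sides are horizontal or vertical. Its
billiard flow preserves the acute angle between the velocity and the horizontal.

\begin{thm}\label{thm:bil}
Let $P$ be any connected rectilinear polygon, and let $P^\lam$ be its horizontal
stretch by the factor $\lam$. For all $\lam$ outside a set of Hausdorff dimension
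less than one, the billiard flow in $P^\lam$ has countable Lebesgue spectrum on
the orthogonal complement of the functions of this angle.
\end{thm}

For example, the billiard in almost every L-shaped table is unitarily equivalent
to the billiard in a square. Yet by \cite{ACF} it is weakly mixing on almost every
invariant surface, while the billiard in a square has discrete spectrum there.

Theorem \ref{thm:main} is deduced from two statements that do not involve $\lam$.
For $s\in\R$ let $\phi^s_t$ be the flow on $X$ with velocity $(s,1)$. Put
$\cD=C_c^\infty(X\setminus\Sigma)$ and $\|f\|_{C^1}=\sup|f|+\sup|\nabla f|$. For
$f\in\cD$ define measures $\sigma_f^s$ on $\R$ and $m_f$ on $\R^2$ by
\[
\langle f\circ\phi^s_t,f\rangle=\int e(\xi t)\,d\sigma^s_f(\xi),\qquad
dm_f(s,\xi)=d\sigma_f^s(\xi)\,ds .
\]
Let $\bx,\by\in H^1(X;\R)$ be the classes of $dx,dy$, and let $\Taut$ be their
span. Every class $v$ splits as $v=v^\tau+v^\perp$, where
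$v^\tau=\alpha\bx+\beta\by$ and $v^\perp$ is symplectically orthogonal to $\Taut$.
We write
\[
\alpha(v)=\alpha,\qquad \xi_v(s)=\beta+\alpha s .
\]
For $w\in H^1(X;\Z)$ with harmonic representative $h_w$, the function
$e_w(p)=e\big(\int_{p_0}^ph_w\big)$ is well defined. If $w$ belongs to
$\Lambda_0=\Taut\cap H^1(X;\Z)$, then $e_w$ is an eigenfunction of every
$\phi^s$, with eigenvalue $\xi_w(s)$.

A measure on $\R^2$ is called \emph{$\gamma$-diffuse}, with constant $A$, if every
disc of radius $r$ has measure at most $Ar^{1+\gamma}$.

\begin{thm}[\bf A dichotomy for $m_f$]\label{thm:dich}
There is $\gamma>0$ such that, for every $f\in\cD$, the measure $m_f$ is a
countable sum of finite measures, each of which is either $\gamma$-diffuse or
carried by a line $\xi=\xi_w(s)$ with $w\in\Lambda_0$.
\end{thm}

\begin{thm}\label{thm:approx}
Suppose that $\Lambda_0$ has rank at most one. There is $\gamma>0$ such that
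every interval contains a compact subinterval $S'\not\ni0$ with the following
property. For each $K>1$ there are functions $f_j\in\cD$ and measures
$m_j\le m_{f_j}$ on $Q=S'\times[K^{-1},K]$ such that the $m_j$ are
$\gamma$-diffuse with a common constant and converge weakly to a measure
$b(s)\,ds\,d\xi$ on $Q$, where $b\ge0$ is bounded and $\int b>0$.
\end{thm}

Theorem \ref{thm:dich} gives absolute continuity. Theorem \ref{thm:approx} gives
equivalence with Lebesgue measure, and with it the multiplicity. Theorem
\ref{thm:main} is derived from them in Section \ref{sec:main}. They are proved in
Sections \ref{sec:34} and \ref{sec:prop}, and Theorem \ref{thm:bil} in Section
\ref{sec:cons}.

Several ingredients have predecessors. Chaika and Hubert \cite{CH} used an affine
deformation as a time change that depends on the direction. Lemma \ref{lem:veech}
is a version of the quantitative form \cite{BS,Fo22} of Veech's criterion
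\cite{Ve}. The use of the growth of $w^\perp$, and of the bundle $V$ below,
follows \cite{AD,CF,ACF}. Lemma \ref{lem:proj} is Falconer's refinement \cite{Fa}
of Marstrand's projection theorem \cite{Mar}. Fayad, Forni and Kanigowski
\cite{FFK} used functions supported on long thin flow boxes to identify a
spectral type, and Theorem \ref{thm:approx} is in that spirit. The main new step
is to estimate $m_f$ on Euclidean squares. On such a square $\xi$ is frozen while
$s$ still ranges over many renormalization scales.

\section{Some notation, terminology and lemmas.}\label{sec:lem}

On a torus, $\Lambda_0$ has rank two and the $e_w$ span $L^2(X)$, so Theorem
\ref{thm:dich} is clear and Theorem \ref{thm:approx} is vacuous. Except in Lemma
\ref{lem:proj} and Sections \ref{sec:main}, \ref{sec:cons}, we therefore assume
that the genus $g$ is at least two. Put
\[
g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad
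u_s=\begin{pmatrix}1&-s\\0&1\end{pmatrix},\qquad M_{t,s}=g_tu_sM .
\]
The orbits of $\phi^s$ are vertical in $M_{t,s}$, and
$g_{t'}u_{s'}M_{t,s}=M_{t+t',\,s+e^{-2t}s'}$. Let $\|\cdot\|_{t,s}$ be the Hodge
norm of $M_{t,s}$ on $H^1(X;\R)$, and put $\|\cdot\|=\|\cdot\|_{0,0}$. The classes
$v^\tau$ and $v^\perp$ are orthogonal for all these norms, and
\begin{equation}\label{eq:taut}
\|v^\tau\|_{t,s}^2=e^{-2t}\alpha(v)^2+e^{2t}\xi_v(s)^2 .
\end{equation}
We use the following known facts.

\smallskip
(F1) (Forni \cite{Fo02}.) For $v\neq0$, the function $\log\|v\|_{t,s}$ of the
variable $s+ie^{-2t}$ is smooth and subharmonic on the upper half-plane. Its
gradient in the metric of curvature $-1$ has length at most $1/2$. In particular,
\begin{equation}\label{eq:lip}
\big|\log\|v\|_{t,s}-\log\|v\|_{t',s'}\big|\le t'-t+1
\quad\text{if } t\le t',\ |s-s'|\le e^{-2t}.
\end{equation}

(F2) (Eskin, Mirzakhani and Mohammadi \cite{EM,EMM}; Wright \cite{Wr}; Filip
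\cite{Fi}.) The closure $\cN$ of $SL(2,\R)M$ is an affine invariant submanifold,
and it carries a natural ergodic $SL(2,\R)$-invariant probability measure $\mu$.
Project the tangent bundle of $\cN$ to absolute cohomology, and let $V$ be the
real form of the sum of its Galois conjugates. Then $V$ is a flat bundle, defined
over $\mathbb Q$, that contains $\Taut$. The Kontsevich--Zorich cocycle has no zero
Lyapunov exponent on $V$ with respect to $\mu$. (As usual, we pass to a finite
cover of $\cN$ on which these objects are genuine bundles.)

We put $\Lambda=V\cap H^1(X;\Z)$, a lattice in $V$, and we fix $\theta\in(0,1)$
smaller than all positive exponents on $V$.

(F3) (Chaika and Eskin \cite{CE}.) Let $\ell>0$. For almost every $s$, the
sequence $(M_{n\ell,s})_{n\ge0}$ equidistributes with respect to $\mu$.

The theorem in \cite{CE} is stated for rotations of $M$ and for continuous time.
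Each ray $t\mapsto M_{t,s}$ is asymptotic to one of the rays considered there. A
limit $\mu'$ of the discrete averages is then $g_\ell$-invariant and satisfies
$\ell^{-1}\int_0^\ell g_t\mu'\,dt=\mu$. Since $\mu$ is ergodic for $g_\ell$, we get
$\mu'=\mu$.

(F4) (Athreya and Forni \cite{AtF}.) There are $a_0\in(0,1]$ and a measurable
function $K_0$, finite almost everywhere, such that
\[
\Big|\frac1T\int_0^TF\circ\phi^s_t\,dt-\int_XF\Big|\le K_0(s)\|F\|_{H^1}T^{-a_0}
\]
almost everywhere on $X$, for all $F\in\cD$ and $T\ge1$.

(F5) (Masur \cite{Mas}; see also \cite{EMa}.) A translation surface, with or
without a marked point, has $O(L^2)$ saddle connections of length at most $L$.

\smallskip
The first lemma says that a fixed class is rarely contracted.

\begin{lem}\label{lem:ld}
Let $v\ne0$, $0<\kappa\le1$ and $0\le t'-t\le k$, and let $I$ be an interval of
length $e^{-2t}$. Then, with an absolute constant $C$,
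\[
\big|\{s\in I:\|v\|_{t',s}\le e^{-\kappa k}\|v\|_{t,s}\}\big|
\le Ce^{-\kappa^2k/8}|I| .
\]
\end{lem}

\begin{proof}
Put $b=\kappa/4$ and $F=\|v\|_{t,s}^{-b}$, viewed as a function on the upper
half-plane. By (F1), its hyperbolic Laplacian is at most $b^2F$. Fix $s_0\in I$,
and let $\bar F(r)$ be the mean of $F$ on the circle of radius $r$ about
$s_0+ie^{-2t}$. Then $(\sinh r\,\bar F')'\le b^2\sinh r\,\bar F$. Hence
$\bar F'(r)\le b^2\max_{[0,r]}\bar F$, and so $\bar F(r)\le e^{b^2r}\bar F(0)$.

The ray from $s_0+ie^{-2t}$ to a point $s\in I$ meets the circle of radius
$2(t'-t)$ at a bounded distance from $s+ie^{-2t'}$. The visual measure on $I$ is
comparable to $ds/|I|$. So the mean of $\|v\|_{t',s}^{-b}$ over $I$ is at most
$Ce^{2b^2k}\|v\|_{t,s_0}^{-b}$. Now apply Markov's inequality and \eqref{eq:lip}.
\end{proof}

\begin{definition}
A surface $M'\in\cN$ is \emph{$\ell$-expanding} if
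\[
\int_I\log\frac{\|v\|_{g_\ell u_sM'}}{\|v\|_{M'}}\,ds>\theta\ell
\]
for every closed unit interval $I\subset[-1,1]$ and every non-zero $v$ in the
fibre of $V$ at $M'$.
\end{definition}

\begin{lem}\label{lem:exp}
The $\ell$-expanding surfaces form an open subset of $\cN$, whose measure tends
to $1$ as $\ell\to\infty$.
\end{lem}

\begin{proof}
Openness follows by compactness. For $\mu$-almost every $M'$, the surface
$u_sM'$ is Oseledets regular for almost every $s$. We show that such an $M'$ is
$\ell$-expanding for all large $\ell$.

If not, the inequality fails along sequences $\ell_n\to\infty$, $I_n\to I$ and
$v_n\to v$, with $\|v_n\|_{M'}=1$. Apply Lemma \ref{lem:ld} to $M'$ and use the
Borel--Cantelli lemma. It shows that, for almost every $s$, the exponent of $v$ at
$u_sM'$ is not negative. Thus $v$ lies outside the stable space. Growth is
uniform on compact sets disjoint from the stable space, and there are no zero
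exponents. So $\liminf\ell_n^{-1}\log\|v_n\|_{g_{\ell_n}u_sM'}$ is at least the
smallest positive exponent, for almost every $s$. These functions are uniformly
bounded by \eqref{eq:lip}, and Fatou's lemma gives a contradiction.
\end{proof}

Let $L$ be a horizontal segment of length one that issues rightwards from a cone
point of $M'\in\cN$. Suppose that $L$ is embedded and that the vertical flow is a
special flow over $L$. Let $T$ be the return map, $L_a$ the intervals it exchanges
and $h_a$ the return times. Let $z_a$ be the cycle that follows an orbit from
$L_a$ until it returns and then closes up along $L$. These cycles generate
$H_1(X;\Z)$ (see \cite{Yo}).

\begin{definition}
The surface $M'$ is \emph{$\rho$-regular} if every such segment $L$ is as above
and satisfies:

{\em(r1)} $\rho<h_a<\rho^{-1}$ for all $a$;

{\em(r2)} the partitions $\{L_a\}$ and $\{TL_a\}$ have no common interior
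endpoint, and every non-empty intersection $TL_b\cap L_a$ is longer than $\rho$;

{\em(r3)} $\dist(v,\Lambda)\le\rho^{-1}\max_a\dist(\langle v,z_a\rangle,\Z)$ for
all $v\in V$, where the left side refers to the Hodge norm of $M'$.
\end{definition}

\begin{lem}\label{lem:reg}
For each $\eps_1>0$ there are $\rho>0$ and an open set of $\rho$-regular surfaces
of measure greater than $1-\eps_1$.
\end{lem}

\begin{proof}
Almost every $M'$ has no horizontal or vertical saddle connection. For almost
every $M'$, moreover, the free endpoints of the segments $L$ lie on no vertical
separatrix. Indeed, this fails for only countably many points of a $g_t$-orbit.

For such an $M'$, the points where $L$ is first met, forwards and backwards, by
the separatrices and by the orbit of the free endpoint are all distinct. This
gives (r1) and (r2) for some $\rho$. The map $v\mapsto(\langle v,z_a\rangle)_a$
embeds the compact torus $V/\Lambda$ in a power of $\R/\Z$, which gives (r3). The
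decomposition into rectangles persists, and varies continuously, near $M'$. So
one value of $\rho$ serves in a neighbourhood of $M'$. Finitely many such
neighbourhoods cover measure greater than $1-\eps_1$.
\end{proof}

\begin{lem}\label{lem:veech}
Let $\rho,\delta_0>0$ and $e^{-\ell}\le\rho/2$. There are $c,C>0$ such that the
following holds for all large $N$. Suppose that $\phi^s$ has no saddle connection,
$\|f\|_{C^1}\le1$ and $\xi\in\R$. Suppose that there are $p$ integers
$n\in[N,2N]$ for which $M_{n\ell,s}$ is $\rho$-regular and
$\dist_{n\ell,s}(\xi\by,\Lambda)\ge\delta_0$. Then $\sigma_f^s(J)\le Ce^{-cp}$ for
every interval $J\ni\xi$ of length $e^{-2N\ell}$.
\end{lem}

\begin{proof}
Fix a rightward horizontal ray from a cone point of $M$, and let $L^t$ be its
initial segment of length $e^{-t}$, for large $t$. It has length one in $M_{t,s}$.
The flow $\phi^s$ is minimal, so $L^t$ cuts almost every orbit into finite arcs.
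Let $E_t$ be the orthogonal projection of $L^2(X)$ onto the functions that, on
each arc, are a constant multiple of $e(\xi\tau)$, where $\tau$ is the time along
the arc. These projections decrease as $t$ increases.

Let $M_{t,s}$ be $\rho$-regular. The arcs over $L_a$ have duration $H_a=e^th_a$,
and $H_a=\langle\by,z_a\rangle$. Two of them are joined by horizontal segments of
length at most $e^{-t}$ in $M$. Hence $|E_tf-F|\le e^{-t}$ for a function $F$
that equals $c_ae(\xi\tau)$ on the whole tower over $L_a$, with constants $c_a$.

Put $F'=E_{t+\ell}f$, and suppose that $TL_b\cap L_a\ne\emptyset$. In $M_{t,s}$,
the part of this intersection outside $L^{t+\ell}$ has length at least $\rho/2$.
Take the orbit through a point of that part, with $\tau=0$ at the point. For
$-H_b<\tau<H_a$ the function $F'$ is a single multiple of $e(\xi\tau)$. The
function $F$ equals $c_be(\xi H_b)e(\xi\tau)$ for $\tau<0$ and $c_ae(\xi\tau)$ for
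$\tau>0$. By (r1),
\[
|c_be(\xi H_b)-c_a|\le C\|F-F'\|_2 .
\]
By (r2), the bipartite graph that joins $TL_b$ to $L_a$ whenever they meet is
connected and has at most $1/\rho$ edges. So all the numbers $c_a$ and
$c_be(\xi H_b)$ lie within $C\|F-F'\|_2$ of one another. It follows that
\[
\max_a|c_a|\cdot\max_b|e(\xi H_b)-1|\le C\|F-F'\|_2 .
\]
If $\dist_{t,s}(\xi\by,\Lambda)\ge\delta_0$, then (r3) gives
$\|E_tf\|_2\le C\|E_tf-E_{t+\ell}f\|_2+Ce^{-t}$. By Pythagoras' theorem,
\begin{equation}\label{eq:gain}
\|E_{t+\ell}f\|_2^2\le(1-c)\|E_tf\|_2^2+Ce^{-2t}.
\end{equation}

Next let $f_J$ be the spectral projection of $f$ on $J$. The Poincar\'e
inequality on each arc gives
$\|f_J-E_tf_J\|_2\le2\pi|J|\,\rho^{-1}e^t\|f_J\|_2$. Also
$\|f_J\|_2^2=\langle E_tf,f_J\rangle+\langle f,f_J-E_tf_J\rangle$. Therefore
\begin{equation}\label{eq:spec}
\sigma_f^s(J)^{1/2}\le\|E_tf\|_2+Ce^t|J| .
\end{equation}
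Apply \eqref{eq:gain} at the first $\lfloor p/2\rfloor$ of the given times
$n\ell$, and \eqref{eq:spec} at the next one. That time is at most
$(2N-p/2+1)\ell$, and the lemma follows.
\end{proof}

The last lemma concerns the maps
\[
\pi_\lam(s,\xi)=\frac{\xi}{\sqrt{1+\lam^2s^2}} .
\]

\begin{lem}\label{lem:proj}
Let $Q$ be a compact rectangle disjoint from the coordinate axes, and let
$0<1-\gamma<\tau<1$. Let $\nu$ be a compactly supported probability measure on
$(0,\infty)$ with $\nu(I)=O(|I|^\tau)$ for all intervals $I$. Let $m$ be a measure
on $Q$ that is $\gamma$-diffuse with constant $A$. Then $\pi_\lam m$ has a density
$p_\lam$ for $\nu$-almost every $\lam$, and
$\int\|p_\lam\|_2^2\,d\nu\le CA^2$, where $C$ does not depend on $m$.
\end{lem}

\begin{proof}
We have $\pi_\lam^{-2}=\xi^{-2}+\lam^2s^2\xi^{-2}$, and the map
$(s,\xi)\mapsto(\xi^{-2},s^2\xi^{-2})$ is bi-Lipschitz on $Q$. So it is enough to
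treat the image $m'$ of $m$ and the linear maps
$(z_1,z_2)\mapsto z_1+\lam^2z_2$.

Let $\chi$ be a smooth compactly supported function equal to $1$ on the image of
$Q$. Then $|\widehat{m'}|^2\le C|\widehat{m'}|^2*|\hat\chi|$. The set of $\lam$
for which the line $\R(1,\lam^2)$ passes within distance $R$ of a point $\zeta$
has $\nu$-measure $O((R/|\zeta|)^\tau)$. Since $\hat\chi$ decays rapidly,
\[
\iint|\widehat{m'}(u,\lam^2u)|^2\,du\,d\nu(\lam)
\le C\int|\widehat{m'}(\zeta)|^2|\zeta|^{-\tau}d\zeta
=C'\iint\frac{dm'(z)\,dm'(z')}{|z-z'|^{2-\tau}} .
\]
The last integral is $O(A^2)$ because $2-\tau<1+\gamma$. Plancherel's theorem
completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Identify the points of $M^\lam$ with those of $X$, and its non-horizontal
directions with the vectors $\pm(s,1)$. The unit speed flow of $M^\lam$ in the
direction $(s,1)$ is $\phi^s_{t/\sqrt{1+\lam^2s^2}}$, and the angular measure is
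equivalent to $ds$. The direction $-(s,1)$ gives the inverse flow, so it is enough
to consider the plus sign.

Choose a sequence $(f_i)$ in $\cD$ that is dense in $L^2(X)$. Put
$m^*=\sum c_im_{f_i}$, where $c_i>0$ and $\sum c_i\|f_i\|_2^2<\infty$. Then
$m_f\ll m^*$ for every $f\in\cD$. For a compact interval $S$, the maximal spectral
type of the geodesic flow of $M^\lam$ on $L^2(X\times S)$ is
\[
\sigma_{\lam,S}=\pi_\lam\big(m^*|_{S\times\R}\big).
\]
This type is symmetric under $\xi\mapsto-\xi$, and its atom at $0$ corresponds to
the invariant functions.

Let $E$ be the set of $\lam$ such that, for some $S$ with rational endpoints, the
restriction of $\sigma_{\lam,S}$ to $\R\setminus\{0\}$ is not equivalent to
Lebesgue measure. This is a Borel set. If $\lam\notin E$, the spectrum on
$\cH(M^\lam,\Theta)$ is absolutely continuous. Moreover $\Theta$ contains
infinitely many disjoint rational intervals, and each of them contributes a copy
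of $L^2(\R)$. So the spectrum is countable Lebesgue.

Let $\gamma\in(0,1)$ serve in both Theorems \ref{thm:dich} and \ref{thm:approx}.
We prove that $\dim E\le1-\gamma$. By Frostman's lemma it suffices to show that
$\nu(E)=0$ for every $\nu$ as in Lemma \ref{lem:proj}. Fix $\nu$ and $S$.

\smallskip\noindent{\bf Absolute continuity.}
Decompose each $m_{f_i}$ by Theorem \ref{thm:dich}. The axis $s=0$ is a null set,
and the axis $\xi=0$ projects to the atom at $0$. Off these axes, the diffuse
pieces have absolutely continuous projections for $\nu$-almost every $\lam$, by
Lemma \ref{lem:proj}. A piece carried by a line $\xi=\xi_w(s)$ with $w\neq0$ has
an absolutely continuous $s$-marginal. The function
$s\mapsto\xi_w(s)/\sqrt{1+\lam^2s^2}$ is analytic and not constant. So the
projection of that piece is absolutely continuous for every $\lam$.

\smallskip\noindent{\bf Domination of Lebesgue measure.}
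Suppose first that $\Lambda_0$ has rank two. Choose a non-zero $w\in\Lambda_0$
such that $\xi_w$ vanishes at an interior point of $S$. The spectral measure of
$e_{nw}$ is equivalent to Lebesgue measure on the image of $S$ under
$n\xi_w(s)/\sqrt{1+\lam^2s^2}$. As $n\to\infty$ these images exhaust $\R$.

Otherwise, apply Theorem \ref{thm:approx} inside $S$. By Lemma \ref{lem:proj}, the
densities $p_j(\lam,\zeta)$ of $\pi_\lam m_j$ form a bounded sequence in
$L^2(d\nu\,d\zeta)$. Testing against continuous functions shows that they converge
weakly in this space to the density $p(\lam,\zeta)$ of $\pi_\lam(b\,ds\,d\xi)$.
Hence $p=0$ almost everywhere on the set where all the $p_j$ vanish. But
$p(\lam,\zeta)>0$ whenever
\[
K^{-1}<\zeta<K\min_{s\in S}(1+\lam^2s^2)^{-1/2}.
\]
Since $\pi_\lam m_j\ll\sigma_{\lam,S}$, the measure $\sigma_{\lam,S}$ dominates
Lebesgue measure on this interval for $\nu$-almost every $\lam$. Let $K\to\infty$
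and use the symmetry. This proves Theorem \ref{thm:main}. \qed

\section{Proofs of Theorems \ref{thm:dich} and \ref{thm:approx}}\label{sec:34}

Both theorems rest on one proposition. It involves a number $\ell>0$ with
$e^{2\ell}\in\N$, and we always write
\[
k=2N\ell .
\]
Given an interval $S=[j,j+1)$ with $j\in\Z$, let $\cI_n$ be its partition into
intervals of length $e^{-2n\ell}$. An \emph{$N$-box} is a square $I\times J$, where
$I\in\cI_N$ and $J=[ie^{-k},(i+1)e^{-k})$ for some $i\in\Z$. Given $\eps>0$, a set
$G\subset S$ and a function $f$, we call the box \emph{heavy} if
\[
m_f\big((I\cap G)\times J\big)\ge e^{-(1+\eps)k}.
\]

\begin{prop}\label{prop:heavy}
There are $\ell,\eps,c>0$ and non-empty finite sets $W_N\subset\Lambda$, with
\[
1\ge\max_{w\in W_N}\|w^\perp\|\to0\quad\text{as }N\to\infty,
\]
that have the following property. For every $S$ as above and every $K>1$, there
are sets $G\subset S$ of measure arbitrarily close to $1$, and constants $C,N_0$
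depending on $G$ and $K$, such that for all $N\ge N_0$ and all $f\in\cD$ with
$\|f\|_{C^1}\le1$:

{\em(a)} There is a set $B_N\subset S$ with $|B_N|\le e^{-cN}$ such that every
point $(s,\xi)\in(G\setminus B_N)\times[-K,K]$ of a heavy $N$-box satisfies
$|\xi-\xi_w(s)|\le e^{-k/2}$ for some $w\in W_N$.

{\em(b)} For $s\in G$ and $w\in W_N$,
\[
\sigma_f^s\big\{\xi:|\xi-\xi_w(s)|\le e^{-k/2}\big\}
\le C|\langle f,e_w\rangle|^2+\frac{e^{-cN}}{\#W_N}.
\]
\end{prop}

We also use the following remark. If $\|w^\perp\|\le1$, then $h_{w^\perp}$ and its
derivatives are bounded on compact subsets of $X\setminus\Sigma$, uniformly in $w$.
So in a flat chart
\begin{equation}\label{eq:phase}
e_w=e(\alpha x+\beta y)\,\Psi_w,\qquad w^\tau=\alpha\bx+\beta\by,
\end{equation}
where each derivative of $\Psi_w$ is bounded uniformly in $w$.

\begin{proof}[\bf Proof of Theorem \ref{thm:dich}]
Assume that $\|f\|_{C^1}\le1$, and fix $S,K,G$. For $w\in\bigcup_{N\ge N_0}W_N$,
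let $Z_w$ be the set of $(s,\xi)$ with $s\in G$ and $|\xi-\xi_w(s)|\le e^{-k/2}$.
Here $k$ corresponds to the first $N\ge N_0$ with $w\in W_N$. Integration by parts
in \eqref{eq:phase} shows that $\langle f,e_w\rangle$ decays faster than any power
of $\|w\|$. By (b), $\sum_wm_f(Z_w)<\infty$. Also
$\sum_Nm_f(B_N\times\R)<\infty$.

So $m_f$-almost every point $(s,\xi)\in G\times[-K,K]$ lies in only finitely many
of the sets $Z_w$ and $B_N\times\R$. Suppose that such a point lies in a heavy
$N$-box for infinitely many $N$. By (a), one class $w$ serves for infinitely many
of these $N$. Then $w^\perp=0$ and $\xi=\xi_w(s)$.

Each remaining point lies, for some $N_1$, in no heavy $N$-box with $N\ge N_1$.
The restriction of $m_f$ to the points with a given $N_1$ is $\eps$-diffuse,
since the sides of the boxes form a geometric sequence. Countably many sets
$G\times[-K,K]$ cover $m_f$-almost all of the plane.
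\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:approx}]
Write $\Lambda_0=\Z w_0$. Choose $S'\not\ni0$ inside one of the intervals $S$. If
$w_0\ne0$, choose it so that $\xi_{w_0}$ does not vanish on $S'$. Fix $K$, and
take $G$ with $|G\cap S'|>0$.

Fix a flat disc with centre $p\notin\Sigma$ and radius $r_0$. Fix a non-zero
smooth function $\varphi\ge0$ supported in the unit disc of $\R^2$. For small
$\delta$ of the form $2^{-j}$, put
\[
\varphi_\delta=\delta^{-3/2}\varphi\big((\,\cdot-p)/\delta\big),
\qquad\text{so that}\quad\|\varphi_\delta\|_{C^1}\le C\delta^{-5/2}.
\]

\smallskip\noindent{\bf Short times.}
Suppose that $s\in S'$ and that an orbit of $\phi^s$ starts within $\delta$ of
$p$, leaves the disc, and returns to within $\delta$ of $p$ by time
$\delta^{-1/4}$. Develop the strip of half-width $3\delta$ about the ray from $p$
with velocity $(s,1)$. It meets $\Sigma\cup\{p\}$ at a distance between $r_0/2$ and
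$C\delta^{-1/4}$. The first point it meets is joined to $p$ by a saddle connection
whose direction is within $C\delta$ of that of $(s,1)$. By (F5), the set of such
$s$ has measure $O(\delta^{1/2})$. By the Borel--Cantelli lemma, there is a set
$G'\subset G\cap S'$ of positive measure on which such a return occurs for no
sufficiently small $\delta$.

For $s\in G'$ and $|t|\le\delta^{-1/4}$ we then have
\[
\langle\varphi_\delta\circ\phi^s_t,\varphi_\delta\rangle
=\delta^{-1}R_s(t/\delta),\qquad
R_s(t)=\int_{\R^2}\varphi\big(z+t(s,1)\big)\varphi(z)\,dz .
\]
Integrate this against Schwartz functions that have compact support in $t$. We
obtain
\begin{equation}\label{eq:flat}
\sigma^s_{\varphi_\delta}(J)\le C|J|\quad\text{for intervals $J$ with }
|J|\ge\delta^{1/4}.
\end{equation}
We also obtain that $\sigma^s_{\varphi_\delta}\to b(s)\,d\xi$ vaguely as
$\delta\to0$, where $b(s)=\int R_s>0$. Put $b=0$ outside $G'$.

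\smallskip\noindent{\bf The measures.}
Fix $A_0$ with $A_0c>5$ and $A_0\ell\eps\ge5$, and put
$N_1=\lceil A_0\log(1/\delta)\rceil$. Apply Proposition \ref{prop:heavy} to
$f=\varphi_\delta/\|\varphi_\delta\|_{C^1}$. Let $m_\delta$ be the restriction of
$m_{\varphi_\delta}$ to the points of $G'\times[K^{-1},K]$ that lie in no heavy
$N$-box with $N\ge N_1$. The $m_\delta$-measure of a disc of radius $r$ is at most
\[
\begin{array}{ll}
Cr^2&\text{if } r\ge\delta^{1/4},\\[1mm]
Cr\delta^{1/4}\le Cr^{1+1/(16A_0\ell)}
 &\text{if } e^{-2N_1\ell}\le r\le\delta^{1/4},\\[1mm]
C\delta^{-5}r^{1+\eps}\le Cr^{1+\eps/2}&\text{if } r\le e^{-2N_1\ell}.
\end{array}
\]
The first two bounds come from \eqref{eq:flat}. So the $m_\delta$ are
$\gamma$-diffuse with a common constant, and $\gamma$ does not depend on $S'$, $K$
or $G$.

It remains to show that the mass discarded from $G'\times[K^{-1},K]$ tends to
zero. Let $W(s)$ be the set of $w\in\bigcup_{N\ge N_1}W_N$ with
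$|\xi_w(s)|\le K+1$. Use (a), \eqref{eq:flat} and (b), counting each $w$ only at
its first index $N\ge N_1$. The discarded mass is at most
\begin{equation}\label{eq:lost}
C\delta^{-5}e^{-cN_1}
+C\sup_{s\in S'}\sum_{w\in W(s)}|\langle\varphi_\delta,e_w\rangle|^2 .
\end{equation}
The first term tends to zero. One integration by parts in \eqref{eq:phase} gives
\[
|\langle\varphi_\delta,e_w\rangle|^2\le C\delta\,(1+\delta|\alpha(w)|)^{-2}.
\]

Fix $R\ge1$. If $w,w'\in W(s)$ and $|\alpha(w)-\alpha(w')|\le R$, then
$\|w-w'\|\le CR$. Only finitely many integer classes have such a norm, and
$\|(w-w')^\perp\|\to0$ uniformly as $\delta\to0$. So for small $\delta$ we have
$w-w'\in\Z w_0$. Also $|\xi_{w-w'}(s)|\le2K+2$. By the choice of $S'$, the number
of such differences is bounded independently of $R$. Thus each interval of length
$R$ contains $\alpha(w)$ for only boundedly many $w\in W(s)$, and the sum in
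\eqref{eq:lost} is $O(\delta+R^{-1})$. Since $R$ is arbitrary, \eqref{eq:lost}
tends to zero.
\end{proof}

\section{Proof of Proposition \ref{prop:heavy}}\label{sec:prop}

\subsection*{The constants}
Fix $\eta>0$ with
\begin{equation}\label{eq:eta}
(4g+4)\eta<\min\big(\theta^2/600,\ a_0\theta/14\big).
\end{equation}
Let $\eps_1\le\eta/5$ be small in terms of $\eta$ and $\theta$, as specified in the
proof of Lemma \ref{lem:deep}. By Lemmas \ref{lem:exp} and \ref{lem:reg} we can
choose $\rho$, then $\ell\ge1/\eps_1$ with $e^{2\ell}\in\N$ and
$e^{-\ell}\le\rho/2$, and then a relatively compact open set $\cG\subset\cN$ of
$\rho$-regular, $\ell$-expanding surfaces with $\mu(\cG)>1-2\eps_1$. Put
$t_n=n\ell$, so that $t_N=k/2$, and
\[
W_N=\big\{w\in\Lambda:\ \|w\|\le e^{2\eta k},\ \|w^\perp\|\le e^{-\theta k/7}\big\}.
\]
For a large integer $N_*$, let $G$ be the set of $s\in S$ such that $\phi^s$ has no
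saddle connection, $K_0(s)\le N_*$, and
\begin{equation}\label{eq:G}
\#\{0\le n\le2N: M_{t_n,s}\notin\cG\}\le5\eps_1N\quad\text{for all }N\ge N_* .
\end{equation}
By (F3) and (F4), $|G|\to1$ as $N_*\to\infty$. From now on $\|f\|_{C^1}\le1$, and
$N$ is large independently of $f$. For $s\in S$, let $s_n$ be the left endpoint of
the interval of $\cI_n$ that contains $s$.

\subsection*{Heavy boxes are close to lines of small slope}

\begin{lem}\label{lem:deep}
There is $\eps\in(0,\eta]$, independent of $S$, $K$ and $N_*$, with the following
property. For every heavy $N$-box $I\times J$ there is $w\in\Lambda$ such that, for
all $(s,\xi)\in I\times J$,
\begin{equation}\label{eq:deep}
|\alpha(w)|\le e^{\eta k},\qquad|\xi-\xi_w(s)|\le e^{-(1-\eta)k},\qquad
\|w^\perp\|_{k/2,s}\le e^{-\theta k/3}.
\end{equation}
\end{lem}

\begin{proof}
Let $\xi_0$ be the left endpoint of $J$. If $\xi_0\by\in\Lambda$, take
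$w=\xi_0\by$. Otherwise put
\[
D_{t,s}(v)=\max\big(\|v^\tau\|_{t,s},\ \|v^\perp\|_{t,s}^{1/\theta}\big),\qquad
Y_n(s)=\min_{w\in\Lambda}\log D_{t_n,s_n}(\xi_0\by-w).
\]
The function $Y_n$ is constant on the intervals of $\cI_n$, and
$|Y_{n+1}-Y_n|\le2\ell/\theta$ by \eqref{eq:lip}.

Over $\cG$, the norms of the non-zero vectors of $\Lambda$ are bounded below. So
there is $\delta_0>0$, depending only on $\cG$, $\ell$ and $\theta$, with the
following property. Suppose that $s'\in I'\in\cI_n$ and $w\in\Lambda$ satisfy
\begin{equation}\label{eq:res}
M_{t_n,s'}\in\cG,\qquad\|\xi_0\by-w\|_{t_n,s'}<\delta_0 .
\end{equation}
Then, for all $(t,s)\in[t_n,t_{n+1}]\times I'$, the class $w$ minimizes
$D_{t,s}(\xi_0\by-w)$, and the minimum is less than $1$. Let $\Gamma_n$ be the
union of the intervals $I'\in\cI_n$ for which \eqref{eq:res} holds with some $s'$
and $w$.

Take such an $I'$, and put $v=\xi_0\by-w$. The surfaces $M_{t_{n+1},s}$, $s\in I'$,
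have the form $g_\ell u_\sigma M_{t_n,s'}$, where $\sigma$ runs over a unit interval
in $[-1,1]$. On average over $I'$, the quantity $\theta^{-1}\log\|v^\perp\|$
increases by at least $\ell$, because $M_{t_n,s'}$ is $\ell$-expanding. The
quantity $\log\|v^\tau\|$ increases on average by at least $\ell-C$. This follows
from \eqref{eq:taut} and the bound
$\int\log|\beta+\alpha\sigma|\,d\sigma\ge\frac12\log(\alpha^2+\beta^2)-C$, valid
on any unit interval in $[-1,1]$. Apply this to the component that realizes
$D_{t_n,s'}(v)$. We get
\begin{equation}\label{eq:drift}
\mathbb E(Y_{n+1}-Y_n\mid\cI_n)\ge\ell-C_\theta\quad\text{on }\Gamma_n,
\end{equation}
where the expectation refers to Lebesgue measure and $C_\theta$ denotes constants
that depend only on $\theta$.

By the Azuma--Hoeffding inequality, we have
\begin{equation}\label{eq:azuma}
Y_{2N}-Y_N\ge\sum_{n=N}^{2N-1}\mathbb E(Y_{n+1}-Y_n\mid\cI_n)-\eps_1N\ell
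\end{equation}
outside a subset of $I$ of relative measure at most
$\exp(-\eps_1^2\theta^2N/32)$.

Call $s\in I\cap G$ \emph{light} if at least $\eps_1N$ indices $n\in[N,2N]$ satisfy
both $M_{t_n,s}\in\cG$ and $\dist_{t_n,s}(\xi_0\by,\Lambda)\ge\delta_0$. By Lemma
\ref{lem:veech}, $\sigma_f^s(J)\le Ce^{-c\eps_1N}$ for every light $s$. For all
other $s$ we have $\sigma^s_f(J)\le1$. So, if $\eps$ is small enough, a heavy box
has a point $s\in I\cap G$ that is not light and satisfies \eqref{eq:azuma}.

By \eqref{eq:G}, this $s$ lies in $\Gamma_n$ for all but $6\eps_1N$ indices
$n\in[N,2N]$. By \eqref{eq:drift}, \eqref{eq:azuma} and $\ell\ge1/\eps_1$,
\[
Y_{2N}(s)-Y_N(s)\ge(1-C_\theta\eps_1)N\ell .
\]
Also $Y_n<0$ on $\Gamma_n$, so $Y_{2N}(s)\le C_\theta\eps_1N\ell$. We choose
$\eps_1$ so small that these two bounds give $Y_N(s)\le-(1-\eta)k/2$. Let $w$
realize $Y_N(s)$. By \eqref{eq:taut},
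\[
|\alpha(w)|\le e^{\eta k/2},\quad|\xi_0-\xi_w(s_N)|\le e^{-k+\eta k/2},\quad
\|w^\perp\|_{k/2,s_N}\le e^{-\theta(1-\eta)k/2}.
\]
The box has side $e^{-k}$, so \eqref{eq:deep} follows.
\end{proof}

\subsection*{Few frequencies can carry much mass}

\begin{lem}\label{lem:few}
Let $R\ge1$, and let $I'\subset S$ be an interval of length $R^{-2}$. Let $\Xi$ be
the set of $\xi$ such that $\sigma_f^{s}[\xi-R^{-1},\xi+R^{-1}]\ge e^{-\eps k}$ for
some $s\in I'$. Then $\Xi$ is covered by $Ce^{2\eps k}$ intervals of length
$R^{-1}$.
\end{lem}

\begin{proof}
Consider the orbits of $\phi^s$ and $\phi^{s'}$ that start at a common point and
run for time $t$. They bound a flat triangle, unless an orbit of intermediate slope
hits $\Sigma$ within that time. The starting points for which this happens have
area at most $Ct^2|s-s'|$. Hence
\[
|\langle f\circ\phi^s_t-f\circ\phi_t^{s'},f\rangle|\le C(1+t^2)|s-s'| .
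\]
Fix a Schwartz function $\psi\ge1_{[-1,1]}$, and put
$\Psi(s,\xi)=\int\psi(R(\zeta-\xi))\,d\sigma_f^s(\zeta)$. By Fourier inversion,
$|\Psi(s,\xi)-\Psi(s',\xi)|\le CR^2|s-s'|$. So there is a set of $Ce^{\eps k}$
points of $I'$ such that every $\xi\in\Xi$ has
$\Psi(s,\xi)\ge\frac12e^{-\eps k}$ at one of them. For each $s$, the sum of
$\Psi(s,\xi)$ over an $R^{-1}$-separated set of $\xi$ is at most $C$. Hence an
$R^{-1}$-separated subset of $\Xi$ has at most $Ce^{2\eps k}$ points.
\end{proof}

\subsection*{Proof of (a)}
Let $0\le n<N$, and let $I'\in\cI_n$ meet $G$. Apply Lemma \ref{lem:few} with
$R=e^{t_n}$, and let $\xi_i$ be the centres of the covering intervals. Let
$\mathcal W(I')$ be the set of $w\in\Lambda$ such that
$\|w-\xi_i\by\|_{t_n,s}\le4e^{\eta k}$ for some $i$ and some $s\in I'$.

By \eqref{eq:G} and \eqref{eq:lip}, every non-zero vector of $\Lambda$ has norm at
least $e^{-\eta k}$ on $\{t_n\}\times I'$. Since $\dim V\le2g$ and $\eps\le\eta$,
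\[
\#\mathcal W(I')\le Ce^{(4g+2)\eta k}.
\]
Define $B_N$ as the union of the sets
\[
\big\{s\in I':\ \|w^\perp\|_{k/2,s}\le e^{-\theta k/6}\|w^\perp\|_{t_n,s}\big\}
\]
over all such $n$ and $I'$, and all $w\in\mathcal W(I')$ with $w^\perp\ne0$. By
Lemma \ref{lem:ld} and \eqref{eq:eta},
\[
|B_N|\le CNe^{(4g+2)\eta k-\theta^2k/288}\le e^{-\theta^2k/600}.
\]

Now let $(s,\xi)\in(G\setminus B_N)\times[-K,K]$ lie in a heavy box $I\times J$,
and let $w$ be given by Lemma \ref{lem:deep}. We claim that
$\|w^\perp\|_{0,s}\le e^{-\theta k/6}$.

If not, let $n\le N$ be the largest index with
$\|w^\perp\|_{t_n,s}>e^{-\theta k/6}$. Then $n<N$ by \eqref{eq:deep}, and
$\|w^\perp\|_{t_n,s}\le1$ by \eqref{eq:lip}. Let $I'\in\cI_n$ contain $I$. Because
the box is heavy, $\sigma_f^{s'}(J)\ge e^{-\eps k}$ for some $s'\in I$. Thus
$\xi\in\Xi$, and $\|(\xi-\xi_i)\by\|_{t_n,s}\le1$ for some $i$. By \eqref{eq:taut}
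and \eqref{eq:deep},
\[
\|(w-\xi\by)^\tau\|_{t_n,s}\le e^{\eta k-t_n}+e^{t_n-(1-\eta)k}\le2e^{\eta k}.
\]
Therefore $w\in\mathcal W(I')$. The last inequality in \eqref{eq:deep} now puts
$s$ in $B_N$, a contradiction.

Finally, $|\alpha(w)|\le e^{\eta k}$ and $|\xi_w(s)|\le K+1$. The norms
$\|\cdot\|_{0,s}$, $s\in S$, are comparable to $\|\cdot\|$. Together with the claim
this gives $w\in W_N$, and \eqref{eq:deep} gives $|\xi-\xi_w(s)|\le e^{-k/2}$.

\subsection*{Proof of (b)}
Let $w\in W_N$, $s\in G$ and $T=e^{\theta k/14}$. The Hodge norm of $w^\perp$ is the
$L^2$ norm of $h_{w^\perp}$. Integrating $h_w$ along orbits therefore gives
\[
\big\|e_w\circ\phi^s_t-e(t\xi_w(s))\,e_w\big\|_2\le C|t|\,\|w^\perp\| .
\]
Also $\|f\bar e_w\|_{H^1}\le C(1+\|w\|)$. Applying (F4) to $f\bar e_w$, we get
\begin{align*}
\Big\|\frac1T\int_0^Te(-t\xi_w(s))\,f\circ\phi^s_t\,dt\Big\|_2
&\le|\langle f,e_w\rangle|+Ce^{2\eta k}T^{-a_0}+CT\|w^\perp\|\\
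&\le|\langle f,e_w\rangle|+Ce^{2\eta k-a_0\theta k/14}.
\end{align*}
By the spectral theorem, the square of the left side is at least
$\frac14\sigma_f^s\{\xi:|\xi-\xi_w(s)|\le(4T)^{-1}\}$, and
$(4T)^{-1}\ge e^{-k/2}$. Since $\#W_N\le Ce^{4g\eta k}$, statement (b) follows from
\eqref{eq:eta}. This proves Proposition \ref{prop:heavy}. \qed

\section{Two consequences of Theorem \ref{thm:main}}\label{sec:cons}

\begin{proof}[\bf Proof of Theorem \ref{thm:bil}]
Take the four images of $P$ under the group generated by the reflections in the
coordinate axes, and glue them along corresponding sides. The result is a connected
translation surface $M$. These reflections commute with horizontal stretching, so
$M^\lam$ is the unfolding of $P^\lam$. The billiard flow in $P^\lam$ is isomorphic
to the geodesic flow of $M^\lam$ on the arc $\Theta=(0,\pi/2)$, and the preserved
angle becomes the direction. Apply Theorem \ref{thm:main}.
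\end{proof}

The second consequence concerns typical surfaces.

\begin{thm}\label{thm:typ}
Let $\mu'$ be any probability measure on a stratum that is invariant under the
Teichm\"uller flow $g_t$, for instance the normalized Masur--Veech measure. For
$\mu'$-almost every $M$ and every arc $\Theta$, the geodesic flow of $M$ has
countable Lebesgue spectrum on $\cH(M,\Theta)$.
\end{thm}

\begin{proof}
The surface $g_tM$ is homothetic to $M^\lam$ with $\lam=e^{2t}$. So the property
holds at almost every point of every $g_t$-orbit. It is a Borel property, and
Fubini's theorem applies.
\end{proof}

\section{Final Comments.}

\subsection{Mixing relative to the direction}
Let $\Phi_t$ be one of the flows in Theorems \ref{thm:main}, \ref{thm:bil} or
\ref{thm:typ}. By the Riemann--Lebesgue lemma, for every $F\in L^2$ the functions
$F\circ\Phi_t$ converge weakly, as $t\to\infty$, to the average of $F$ over the
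invariant surfaces. This property is called Keplerian shear in \cite{Th}. It holds
although, by \cite{Ka}, the flow mixes on none of these surfaces.

\subsection{What is not proved}
We do not know whether the set $E$ in Theorem \ref{thm:main} can be non-empty.
Theorems \ref{thm:dich} and \ref{thm:approx} hold with no exceptional parameter,
and they apply to the unfolding of every rational polygon. The exceptional set
enters only through Lemma \ref{lem:proj}, which says nothing about one prescribed
projection. If the reflections in the sides of a polygon generate a rotation of
order at least three, then no non-trivial stretch commutes with them. Our argument
does not determine the spectral type of such billiards, nor that of irrational ones.

\smallskip
{\bf Question}. Does the billiard flow in every rational polygon have countable
Lebesgue spectrum on the orthogonal complement of its invariant functions?

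\end{document}
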